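\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{assm*}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\qea}{q_{EA}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
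\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Spectral gap estimates throughout the spin glass phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that local, reversible dynamics of a mixed $p$-spin glass have an
exponentially small spectral gap whenever the Parisi measure is not a single
atom. This holds for Ising and spherical spins, for every mixture and for every
external field. It removes the convexity and replicon hypotheses from a theorem
of Ben Arous and Jagannath. In particular, Glauber dynamics for the
Sherrington--Kirkpatrick model are exponentially slow for every $\beta>1$ at
zero field, and everywhere beyond the de Almeida--Thouless line. The barriers
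surround states of exponentially small Gibbs mass, which we find by evolving
the disorder. The main static input is a Guerra--Talagrand bound for many
nearby replicas that does not require convexity.
\end{abstract}
\maketitle

\section{Introduction}

We show that Replica Symmetry Breaking (RSB) is by itself enough to make the
dynamics of a mean field spin glass exponentially slow. For Ising and spherical
mixed $p$-spin models, with any mixture and any external field, local
reversible dynamics have an exponentially small spectral gap as soon as the
Parisi measure is not a single atom.

The closest earlier result is due to Ben Arous and Jagannath \cite{BAJ}. They
reached this conclusion under two further hypotheses: the covariance $\xi$ is
convex, and the replicon eigenvalue is strictly positive at some point of the
support of the Parisi measure. They left the non-convex case, which includes
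the pure $3$-spin model, as an open question. Their second hypothesis forces a
point of the support to be isolated. It therefore fails for the zero-field
Sherrington--Kirkpatrick (SK) model, whose Parisi measure is supported on an
interval for every $\beta>1$ \cite{Lop1}.

For the SK model, Sellke \cite{Sel} proved exponentially slow mixing at
sufficiently large $\beta$, using the gapped configurations of \cite{DGZ,MSS}.
Recent preprints show that, at zero field, Glauber dynamics have a spectral gap
of order $1/N$ for $\beta<1$ \cite{OA1} and mix in polynomial time at $\beta=1$
\cite{OA2}. For $\beta>1$, the time to equilibrium from a \emph{typical}
equilibrium configuration lies between two stretched exponentials
\cite{OA3,OA4}. To our knowledge, the order of the worst-case mixing time was
not known between $\beta=1$ and Sellke's regime. For other models, slow mixing
is known for pure spherical models \cite{GJ,BAJ2}, for pure Ising models of
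large degree \cite{KW}, and near a discontinuous transition \cite{AES}. Several
of these results reach into the replica symmetric phase, which we do not study.

In view of \cite{OA4}, an argument that covers the SK model has to look at
atypical states. Ours is by contradiction. Suppose that no half-space is a
bottleneck. We first show that the Parisi measure is then marginally stable
near the top of its support, and that violating ultrametricity there has an
exponential cost. It follows that the cheap ways of leaving a pure state are
all positively correlated with one another. We then let the disorder evolve by
the Ornstein--Uhlenbeck flow. In the RSB phase every pure state loses weight at
a positive rate. Hence a typical disorder has exponentially many well separated
states, each of which is dominant for some nearby disorder. Their barrier
heights are close to zero and, by the first step, they respond to fresh
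disorder in different ways. A short time later one of them has a positive
barrier.

Several ingredients come from earlier work. Deducing slow mixing from
Guerra--Talagrand bounds with a Lagrange multiplier is the strategy of
\cite{BAJ}. A free energy cost for violating ultrametricity was predicted by
Franz, Parisi and Virasoro \cite{FPV}, and Talagrand proposed to detect it with
multi-replica bounds \cite[Section 15.7]{TalBook}; we carry this out in one
local regime. To dispense with convexity we combine Panchenko's synchronization
theorem \cite{PanVec} with a new matrix inequality. Arguments with barycenters
of many replicas go back to \cite{PanUlt,Sub}, and Chatterjee \cite{Cha} used
the Ornstein--Uhlenbeck flow to produce multiple valleys.

\subsection{Ising Spin Models}

Let $\Sigma_N=\{-1,1\}^N$, with uniform measure $d\sigma$. For $a,b\in\R^N$ we
write $\ip ab=\frac1N\sum_ia_ib_i$ and $\norm a^2=\ip aa$. The overlap of two
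configurations is $R_{12}=\ip{\sigma^1}{\sigma^2}$. Fix $h\in\R$ and
$\xi(t)=\sum_{p\ge1}\beta_p^2t^p$, where $\xi(1+\eps)<\infty$ for some $\eps>0$
and $\beta_p\neq0$ for some $p\ge2$. Let $H$ be the centered Gaussian process
with $\E H(\sigma^1)H(\sigma^2)=N\xi(R_{12})$, and let
\[
\pi(d\sigma)\propto\exp\Big(H(\sigma)+h\sum_i\sigma_i\Big)\,d\sigma
\]
be the Gibbs measure. The temperature is absorbed in $\xi$ and $h$. We consider
any transition matrix on $\Sigma_N$ that is reversible for $\pi$ and changes at
most one spin per step. Its spectral gap is denoted by $\lambda_1$.

For a probability measure $\mu$ on $[0,1]$, put $x(u)=\mu([0,u])$ and let $\phi$
solve
\begin{equation}\label{eq:pde}
\partial_u\phi+\tfrac12\xi''(u)\big(\phi_{yy}+x(u)\phi_y^2\big)=0,
\qquad \phi(1,y)=\log\cosh y .
\end{equation}
With $g$ a standard Gaussian, the Parisi functional is
\[
P(\mu)=\E\,\phi(0,h+\beta_1g)-\frac12\int_0^1u\,\xi''(u)\,x(u)\,du .
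\]
Its minimum is the limiting free energy $F$. From now on $\mu$ denotes its
unique minimizer, the \emph{Parisi measure}, and $\qea=\max\supp\mu$. The RSB
phase is the set of $(\xi,h)$ for which $\mu$ is not a single atom.

Our barriers are boundaries of half-spaces. For $m\in[-1,1]^N$ and $r\in\R$ let
\[
K=\{\sigma:\ip m\sigma\ge r\},\qquad
\partial K=\{\sigma:r\le\ip m\sigma<r+2/N\}.
\]

\begin{defn}\label{def:barrier}
The \emph{barrier height} of $\pi$ is
\[
b_N=\frac1N\log^+\sup_K\frac{\min\{\pi(K),\pi(K^c)\}}{\pi(\partial K)},
\]
where the supremum is over half-spaces with $0<\pi(K)<1$.
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that the Parisi measure is not a single atom. Then there is
$c=c(\xi,h)>0$ such that, for all large $N$, with probability at least
$1-e^{-cN}$ we have $b_N\ge c$ and
\[
\lambda_1\le e^{-cN}
\]
for every reversible nearest-neighbor chain.
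\end{thm}

The exponential order is optimal, since $\lambda_1\ge e^{-CN}$ for the
Metropolis chain \cite{BAJ}. The proof does not give a value for $c$.

\begin{cor}\label{cor:SK}
Consider the SK model $\xi(t)=\beta^2t^2/2$. Suppose that either
\begin{enumerate}
\item $h=0$ and $\beta>1$, or
\item $h\ne0$ and $\beta^2\E\sech^4(\beta\sqrt{q_0}\,g+h)>1$, where
$q_0=\E\tanh^2(\beta\sqrt{q_0}\,g+h)$.
\end{enumerate}
Then, for some $c>0$ and all large $N$, the mixing time of Glauber dynamics is
at least $e^{cN}$ with probability at least $1-e^{-cN}$.
\end{cor}

Together with \cite{OA1,OA2}, this identifies $\beta=1$ as the exact threshold
for exponentially slow mixing at zero field. By \cite{Lop2}, the second case is
the entire RSB phase at nonzero field.

\subsection{Spherical Models}

Now replace $\Sigma_N$ by the sphere $\{\sigma\in\R^N:\norm\sigma=1\}$, with
normalized volume $d\sigma$. The Parisi measure is the minimizer of the
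Crisanti--Sommers functional. Let $\lambda_1$ be the spectral gap of the
Langevin dynamics, whose Dirichlet form is $\int\abs{\nabla f}^2d\pi$.

\begin{thm}\label{thm:sph}
Suppose that the Parisi measure of the spherical model is not a single atom.
Then there is $c=c(\xi,h)>0$ such that $\prob(\lambda_1>e^{-cN})\le e^{-cN}$ for
all large $N$.
\end{thm}

\noindent\textbf{Dynamical phase transitions.} For $\xi=\beta^2\xi_0$, let
$\beta_s$ be the supremum of those $\beta$ for which $\mu$ is an atom. Let
$\beta_d$ be the infimum of those $\beta$ for which $\lambda_1$ is exponentially
small with probability tending to one. The following inequality was proved in
\cite{BAJ} for a class of convex models with $\xi_0''(0)=0$.

\begin{cor}\label{cor:transition}
For every Ising or spherical model and every $h$, we have $\beta_d\le\beta_s$.
\end{cor}

\subsection{Outline of Paper}

In Section \ref{sec:geometry} we relate barriers to the spectral gap and
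describe the Gibbs measure when there is no barrier. Section \ref{sec:GT}
proves the Guerra--Talagrand bound. Section \ref{sec:ultra} applies it to obtain
marginal stability and the cost of violating ultrametricity. Theorem
\ref{thm:main} is proved in Section \ref{sec:ising}, Theorem \ref{thm:sph} in
Section \ref{sec:sph}, and the corollaries in Section \ref{sec:examples}. The
standard facts (A1)--(A5) that we use are stated in Appendix \ref{app}.

\section{The Gibbs measure in the absence of a free energy barrier}
\label{sec:geometry}

\subsection{Barriers and the spectral gap}

\begin{lem}\label{lem:gap}
We have $\lambda_1\le2e^{-Nb_N}$ and
$\prob(\abs{b_N-\E b_N}>\eps)\le2e^{-N\eps^2/(8\xi(1))}$.
\end{lem}
\begin{proof}
Flipping a spin changes $\ip m\sigma$ by at most $2/N$, so the chain can leave
$K$ only from $\partial K$. Testing with the indicator of $K$ gives
$\lambda_1\le\pi(\partial K)/(\pi(K)\pi(K^c))$, and always $\lambda_1\le2$. This
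proves the first bound. The second holds because $b_N$ is a
$2\sqrt{\xi(1)/N}$-Lipschitz function of the Gaussian couplings.
\end{proof}

It is thus enough to show that $\liminf\E b_N>0$. In Sections
\ref{sec:geometry}, \ref{sec:ultra} and \ref{sec:ising} we work under the
following hypothesis, and in the end contradict it.

\begin{assm*}[\textbf{NB}]
The measure $\mu$ is not a single atom, and $\E b_N\to0$ along a subsequence.
\end{assm*}

All limits are taken along this subsequence, and ``w.h.p.'' means with
probability tending to one.

\subsection{Free overlaps}

Write $R$ for the overlap matrix of $k$ replicas.

\begin{defn}
A $k\times k$ matrix $Q$ is \emph{free} if there are $\eps_N\to0$ such that,
along a further subsequence,
$\pi^{\otimes k}(\norm{R-Q}_\infty\le\eps_N)\ge e^{-\eps_NN}$ w.h.p. For $k=2$ we
speak of a free overlap.
\end{defn}

By a diagonal argument, the free matrices form a closed set. By (A1) and a
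finite covering, a compact set containing no free matrix has a neighborhood $U$
such that, for some $c>0$,
\begin{equation}\label{eq:costly}
\pi^{\otimes k}(R\in U)\le e^{-cN}\quad\text{w.h.p.}
\end{equation}
The next lemma is proved as in \cite[Section 7]{BAJ}.

\begin{lem}\label{lem:support}
If an open interval $J$ meets $\supp\mu$, then
$\pi^{\otimes2}(R_{12}\in J)\ge e^{-o(N)}$ w.h.p.
\end{lem}
\begin{proof}
Replace $\xi$ by $\xi+\eps^2\sum_{p\ge1}2^{-p}t^p$. For small $\eps$, the new
Parisi measure charges $J$, by (A2). By (A3), $\E\pi^{\otimes2}(R_{12}\in J)$
stays bounded below in the new model. By (A1),
$\frac1N\E\log\pi^{\otimes2}(R_{12}\in J)$ then tends to $0$ in the new model,
and it differs from the same quantity in the old model by $O(\eps)$. Let
$\eps\to0$.
\end{proof}

Let $q$ be the largest free overlap, so that $q\ge\qea>0$. We pass to a
subsequence along which $q$ is realized. This creates no new free matrices. We
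will see in Proposition \ref{prop:marginal} that $q=\qea$.

\subsection{Pure states}

Fix $q'$ with $\min\supp\mu<q'<\qea$. Let $0<\kappa\le\delta<(q-q')/10$ and
$\ell=\lceil1/\kappa\rceil$. For a vector $m$ define
\[
K_m(r)=\{\sigma:\ip m\sigma\ge q-r\},\qquad C_m=K_m(\kappa),\qquad
S_m=\partial K_m(\delta).
\]
We call $C_m$ the \emph{core} and $S_m$ the \emph{shell} of $m$. Let $\cM$ be the
finite set of averages $m$ of $\ell$ configurations such that
$\norm m^2\le q+2\kappa$ and $C_m\ne\emptyset$. For $S\subset\Sigma_N$, let
$\pi_S=\pi(\cdot\,|\,S)$ and let $m_S$ be the barycenter of $\pi_S$.

\begin{lem}\label{lem:geometry}
For all sufficiently small $\eta>0$, depending on $\kappa$, the following hold
w.h.p.
\begin{enumerate}
\item[(a)] Let $m\in\cM$, $r\ge\kappa$ and $S\subset K_m(r)$, with
$\pi(S)\ge e^{-2\eta N}$. Then $\norm{m_S}^2\le q+2\kappa$ and
$\norm{m_S-m}^2\le6r$. Moreover, for every $e$ with $\norm e\le1$,
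\[
\pi_S\big(\ip e{\sigma-m}^2>6r\big)\le2e^{-\eta N},\qquad
\pi_S^{\otimes2}\big(R_{12}\notin[q-4r-6\kappa,\,q+\kappa]\big)\le2e^{-\eta N}.
\]
\item[(b)] $\max_{m\in\cM}\pi(C_m)\ge e^{-o(N)}$.
\item[(c)] $\pi(S_m)\ge e^{-o(N)}\pi(C_m)$, uniformly in $m\in\cM$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:costly} we may assume that
$\pi^{\otimes2}(R_{12}>q+\kappa)\le e^{-cN}$. Take $\eta\le c/(20\ell)$. Every $S$
with $\pi(S)\ge e^{-cN/3}$ then satisfies
$\norm{m_S}^2=\pi_S^{\otimes2}(R_{12})\le q+2\kappa$. If $a$ lies in the convex hull
of $K_m(r)$ and $\norm a^2\le q+2\kappa$, then
\begin{equation}\label{eq:close}
\norm{a-m}^2\le2r+4\kappa .
\end{equation}
This applies to $a=m_S$. It also shows that the two sets
$\{\sigma\in S:\pm\ip e{\sigma-m}>\sqrt{6r}\}$ have measure less than
$e^{-3\eta N}$. We have proved (a), except for the lower bound on $R_{12}$.

Let $E$ be a set of pairs with $\pi^{\otimes2}(E)=e^{-\zeta N}$, where
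$\zeta\le5\eta$. By Jensen's inequality, the event that $(\sigma,\tau^j)\in E$ for
all $j\le\ell$ has $\pi^{\otimes(\ell+1)}$-measure at least $e^{-\ell\zeta N}$.
Discard the tuples in which two of the $\tau^j$ have overlap above $q+\kappa$;
they have measure at most $\ell^2e^{-cN}$. By Fubini's theorem there are
$\tau^1,\dots,\tau^\ell$, whose average $\bar\tau$ has
$\norm{\bar\tau}^2\le q+2\kappa$, and a set $S'$ with
$\pi(S')\ge\frac12e^{-\ell\zeta N}$, such that $(\sigma,\tau^j)\in E$ for all
$\sigma\in S'$ and all $j$.

Taking $E=\{R_{12}\ge q-\kappa\}$ gives (b). Next let $E$ be the set of pairs in
$K_m(r)$ with overlap below $q-4r-6\kappa$. If it had measure at least
$e^{-5\eta N}$, both $m_{S'}$ and $\bar\tau$ would satisfy \eqref{eq:close}, and
\[
\ip{m_{S'}}{\bar\tau}=\ip{m_{S'}-m}{\bar\tau-m}+\ip m{m_{S'}+\bar\tau}-\norm m^2
\ge q-4r-6\kappa ,
\]
contrary to the definition of $E$. So $\pi^{\otimes2}(E)<e^{-5\eta N}$, which
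completes (a).

In particular, pairs in $K_m(\delta)$ with overlap below $q'$ have measure at
most $e^{-5\eta N}$. By Lemma \ref{lem:support}, all pairs with overlap below
$q'$ have measure at least $e^{-o(N)}$. Hence $\pi(K_m(\delta)^c)\ge e^{-o(N)}$,
and (c) follows from $b_N=o(1)$.
\end{proof}

Call $m\in\cM$ \emph{heavy} if $\pi(C_m)\ge e^{-\eta N}$. For heavy $m$, part (a)
applies to both $C_m$ and $S_m$, and
\begin{equation}\label{eq:norm-m}
q+2\kappa\ge\norm m^2\ge2\ip m{m_{C_m}}-\norm{m_{C_m}}^2\ge q-4\kappa .
\end{equation}

Let $Q(\delta,u)$ be the following overlap matrix of $n+2$ replicas. The first
$n$ replicas have mutual overlaps $q$, each of them has overlap $q-\delta$ with
each of the last two, and the last two have overlap $u$. Let $Q(\delta)$ be its
restriction to the first $n+1$ replicas.

\begin{cor}\label{cor:sample}
Fix $n$. W.h.p.\ the following holds for every heavy $m$. Draw $n$ replicas from
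$\pi_{C_m}$ and two from $\pi_{S_m}$, independently. With probability $1-o(1)$,
their overlap matrix is within $O(\sqrt\kappa)$ of $Q(\delta,u)$ for some
$u\ge q-4\delta$. Consequently $Q(\delta)$ is free.
\end{cor}
\begin{proof}
The overlaps within the core and within the shell are controlled by the last
bound in (a). For the mixed overlaps, apply (a) to $C_m$ with $e=\tau\in S_m$. For
the final claim, take $m$ as in (b), use (c), and let $\kappa\to0$.
\end{proof}

\section{A Guerra--Talagrand bound without convexity}\label{sec:GT}

\subsection{The functional}

Functions of matrices are applied entrywise, $\preceq$ is the positive
semidefinite order, and $\one$ is the vector of ones. Let
$\theta(t)=t\xi'(t)-\xi(t)$. A \emph{path} is a function $\sq$ from $[0,1)$ to
symmetric $k\times k$ matrices with entries in $[0,1]$, such that $A=\xi'(\sq)$ is
positive semidefinite and non-decreasing. We say that an increment of $A$ made
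at time $\nu$ has \emph{exponent} $\nu$.

Suppose first that $A=A_l$ on $[\nu_l,\nu_{l+1})$, where
$0=\nu_0<\dots<\nu_{L+1}=1$. Let $Y_0,\dots,Y_L$ be independent centered Gaussian
vectors with covariances $A_l-A_{l-1}$, where $A_{-1}=0$. For symmetric matrices
$Q$ and $\Lambda$, set
\[
Z_L=\log\int_{\{\pm1\}^k}\exp\Big(\big(h\one+\textstyle\sum_lY_l\big)\cdot\varsigma
+\frac12\varsigma^T\big(\xi'(Q)+\Lambda-A_L\big)\varsigma\Big)d\varsigma ,
\qquad Z_{l-1}=\frac1{\nu_l}\log\E_{Y_l}e^{\nu_lZ_l},
\]
where $d\varsigma$ is uniform, and
\begin{equation}\label{eq:GT-functional}
\cP(Q,\sq,\Lambda)=\E Z_0+\frac12\sum_{i,j}\Big(\int_0^1\theta(\sq_{ij})\,d\nu
-\theta(Q_{ij})-\Lambda_{ij}Q_{ij}\Big).
\end{equation}
This is the usual functional. It is Lipschitz for the $L^1$ distance between
paths, and so extends to all paths \cite{PanVec}. Increments with exponent $1$
are absorbed in the quadratic term of $Z_L$.

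\begin{thm}\label{thm:GT}
Fix $q\in(0,1]$. For every sufficiently large $k$ there is $\delta_k>0$ with the
following property. Suppose that, for some $\nu_*\le1/k$:
\begin{enumerate}
\item for $\nu<\nu_*$, we have $\sq(\nu)=u(\nu)\one\one^T$ with $u(\nu)\in\supp\mu$;
\item for $\nu\ge\nu_*$, all entries of $\sq(\nu)$ are within $\delta_k$ of $q$;
\item the off-diagonal entries of $Q$ are within $\delta_k$ of $q$.
\end{enumerate}
If $Q$ is free, then $\cP(Q,\sq,\Lambda)\ge kF$ for every $\Lambda$.
\end{thm}

For convex $\xi$ this is standard and needs none of (1)--(3). In general, the
error term of the interpolation is
\[
\cE(\sr,\sq)=\sum_{i,j}\sd(\sr_{ij},\sq_{ij}),\qquad
\sd(t,u)=\xi(t)-\xi(u)-\xi'(u)(t-u),
\]
and it can be negative. The next lemma shows that it is nonnegative on average.

\subsection{A matrix inequality}

\begin{lem}\label{lem:matrix}
The constants in Theorem \ref{thm:GT} can be chosen so that, under (1)--(3),
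every non-decreasing $\sr(\nu)$ with $0\preceq\sr(\nu)\preceq Q$ satisfies
$\int_0^1\cE(\sr(\nu),\sq(\nu))\,d\nu\ge0$.
\end{lem}
\begin{proof}
We may assume that $\beta_p\ne0$ for some odd $p\ge3$, since otherwise $\xi$ is
convex. Write a matrix $\sr\succeq0$ as the Gram matrix of vectors $b_1,\dots,b_k$
with mean $\bar b$, and put
\[
c_i=\abs{b_i-\bar b}^2,\qquad
J(\sr)=q\sum_{p\ge3\text{ odd}}\beta_p^2\sum_ic_i^{p-1}.
\]
Both quantities are non-decreasing in $\sr$. For $\sr\preceq Q$ and small
$\delta_k$ we have $c_i\le1$.

\emph{Step 1: there is $s_0>0$ such that $\cE(\sr,\sq(\nu))\ge0$ if
$\max_ic_i<s_0$.} One checks on monomials that $\sd(t,u)\ge0$ for $t\ge-u$. If
$\beta_2\ne0$, then $\xi$ is convex on some interval $[-s_0,1]$. If $\beta_2=0$, then
$\Gamma'(0)=0$ in (A5), while $\Gamma(u)=u$ on $\supp\mu$, so $\supp\mu$ does not
accumulate at $0$. In both cases there is $s_0>0$ such that $\sd(t,u)\ge0$ when
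$t\ge-s_0$ and either $u\in\supp\mu\setminus\{0\}$ or $u\ge q/2$. If
$\max_ic_i<s_0$, then $-4\sr_{ij}\le\abs{b_i-b_j}^2<4s_0$, so this applies to every
entry. In the remaining case $\sq(\nu)=0$, Schur's product theorem gives
$\cE(\sr,0)\ge0$.

\emph{Step 2: $\cE(\sr,u\one\one^T)\ge-kJ(\sr)$ for $u\in[0,1]$.} Let
$\bar v=\abs{\bar b}$, and let $v_i$ be the component of $b_i$ along $\bar b$ (along
any unit vector if $\bar b=0$). Then $\sr=vv^T+\sr^\perp$ with $\sr^\perp\succeq0$, and
\begin{equation}\label{eq:split}
\cE(\sr,u\one\one^T)=k^2\sd(\bar v^2,u)+\sum_{p\ge2}\beta_p^2g_p,\qquad
g_p=\sum_{i,j}\sr_{ij}^p-k^2\bar v^{2p}.
\end{equation}
The first term is nonnegative, and so is $g_p$ for even $p$. Let $p$ be odd and
expand $(v_iv_j+\sr^\perp_{ij})^p$. By Schur's theorem each term of the binomial
expansion has a nonnegative sum over $i,j$. Hence
\begin{equation}\label{eq:gp}
g_p\ge\Big(\sum_iv_i^p\Big)^2-k^2\bar v^{2p}
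+p\sum_{i,j}v_iv_j(\sr_{ij}^\perp)^{p-1}
\ge-2k\sum_i(\bar v\,v_i^-)^p .
\end{equation}
The last step uses $\sum_iv_i^p\ge k\bar v^p-\sum_i(v_i^-)^p$. If $v_i<0$, then
$c_i\ge(\bar v+v_i^-)^2$, so $(\bar vv_i^-)^p\le\bar v^2c_i^{p-1}/4$. Since
$\bar v^2\le k^{-2}\one^TQ\one\le2q$, the claim follows.

\emph{Step 3: $\cE(\sr,\sq(\nu))\ge2J(\sr)$ if $\nu\ge\nu_*$ and
$\max_ic_i\ge s_0$.} By compactness, it suffices to prove the strict inequality
for large $k$ when $Q=q\one\one^T+(1-q)I$ and $\sq=q\one\one^T$. Let $w=v-\bar v\one$.
From $vv^T\preceq Q$ we get $\abs w\le1$, so $g_p\ge-2k$ by \eqref{eq:gp}. Also
$J\le k\xi(1)$. If $\abs{\bar v^2-q}\ge k^{-1/4}$, the first term of
\eqref{eq:split} is at least $ck^{3/2}$ and we are done.

Otherwise, apply the Cauchy--Schwarz inequality for the form $Q-\sr$ to $w$ and
$\one$. As $\sr\one=k\bar v\,v$, this gives
$\bar v^2\abs w^2\le q+1/k-\bar v^2\le2k^{-1/4}$. So, as $k\to\infty$, we have
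$\abs w=o(1)$ and $v_i=\sqrt q+o(1)>0$. For odd $p$, the first inequality in
\eqref{eq:gp} now yields
\[
g_p\ge p\sum_iv_i^2(c_i-w_i^2)^{p-1}
\ge(3q-o(1))\sum_ic_i^{p-1}-p^2\abs w^2 .
\]
Thus $\cE\ge(3-o(1))J-o(1)$. This exceeds $2J$, because $\max_ic_i\ge s_0$ bounds
$J$ below by a constant independent of $k$.

\emph{Conclusion.} By Steps 1 and 3 the integrand is nonnegative on $[\nu_*,1)$.
It can be negative on $[0,\nu_*)$ only if $\max_ic_i\ge s_0$ at $\nu_*$. In that
case monotonicity bounds the integral below by
$(2(1-\nu_*)-k\nu_*)J(\sr(\nu_*))\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:GT}}

We may assume that $\sq$ is a step function. Let $(v_\alpha)$ be the Ruelle
cascade with parameters $\nu_1,\dots,\nu_L$. Let $Y^\alpha(j)$, $j\le N$, be
independent centered Gaussian fields in $\R^k$ with
$\E Y^\alpha(Y^{\alpha'})^T=A_{\alpha\wedge\alpha'}$. For $s\in[0,1]$ set
\[
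\varphi(s)=\frac1N\E\log\sum_\alpha v_\alpha\int_{\norm{R-Q}_\infty\le\eps_N}
\exp\Big(\sqrt s\sum_iH(\sigma^i)+\sum_{i,j}\big(h+\sqrt{1-s}\,Y_i^\alpha(j)\big)\sigma_j^i
+h_N\Big)\,d\sigma^1\cdots d\sigma^k .
\]
Here $h_N=h_N(\sigma^1,\dots,\sigma^k,\alpha)$ is the perturbation of
\cite[Section 5]{PanVec} for $k+1$ vectors, the last of which encodes $\alpha$; see
also \cite{CM}. It is a centered Gaussian field with variance $o(N)$, and it
depends on auxiliary parameters that are averaged in $\E$. Let
$R'=(\ip{\sigma^i}{\tilde\sigma^j})_{i,j}$ be the cross overlap of two samples
$(\sigma,\alpha)$ and $(\tilde\sigma,\tilde\alpha)$ from the interpolating measure. We
use the following results from \cite{PanVec}.
\begin{itemize}
\item For each $s$, the matrix Ghirlanda--Guerra identities hold asymptotically,
on average over the auxiliary parameters.
\item In any limit in which they hold, $R'$ is symmetric and positive
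semidefinite, and $(R',\alpha\wedge\tilde\alpha)$ is a non-decreasing function of a
single real random variable.
\end{itemize}
The field $h_N$ is a sum of independent contributions from the ancestors of
$\alpha$. So, by the invariance of the cascade \cite[Theorem 4.4]{PanBook},
$\alpha\wedge\tilde\alpha$ still equals $l$ with probability $\nu_{l+1}-\nu_l$.
Gaussian integration by parts gives
\[
\varphi'(s)=\frac12\sum_{i,j}\Big(\xi(Q_{ij})-A_{L,ij}Q_{ij}
+\int_0^1\theta(\sq_{ij})\,d\nu\Big)
-\frac12\E\big\langle\cE(R',\sq_{\alpha\wedge\tilde\alpha})\big\rangle_s+o(1),
\]
where $\sq_l$ is the value of $\sq$ on $[\nu_l,\nu_{l+1})$.

In a limit as above, $(R',\sq_{\alpha\wedge\tilde\alpha})$ has the law of
$(\sr(\nu),\sq(\nu))$, with $\nu$ uniform and $\sr$ non-decreasing. By the
Cauchy--Schwarz inequality, $\sr\preceq Q$. Lemma \ref{lem:matrix} therefore gives
$\liminf_N\E\langle\cE\rangle_s\ge0$ for each $s$. Since $Q$ is free,
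$\varphi(1)\to kF$ along a subsequence. Inserting the quadratic term of $Z_L$ and
dropping the constraint gives
\[
\varphi(0)\le\E Z_0-\frac12\sum_{i,j}\big(\xi'(Q)+\Lambda-A_L\big)_{ij}Q_{ij}+o(1).
\]
Integrating in $s$ and using Fatou's lemma, we obtain $kF\le\cP(Q,\sq,\Lambda)$.
\qed

\section{The cost of violating ultrametricity}\label{sec:ultra}

We return to Assumption \textbf{NB}. The local field process $X$ and the function
$\Gamma(u)=\E\phi_y(u,X_u)^2$ are defined in Appendix \ref{app}. The goal of this
section is the following theorem. Note that $Q(\delta,u)$ is ultrametric only when
$u\ge q-\delta$.

\begin{thm}\label{thm:ultra}
There is $n$ such that, for all sufficiently small $\delta>0$, the matrix
$Q(\delta,u)$ is not free for any $u\in[q-4\delta,\,q-\frac32\delta]$.
\end{thm}

\subsection{Marginal stability}

\begin{prop}\label{prop:marginal}
We have $q=\qea<1$, and $\Gamma(u)=u$ on a left neighborhood of $q$. Let
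$x_*=\mu([0,q))$, $v=\phi_{yy}(q,X_q)$ and $v'=\phi_{yyy}(q,X_q)$. Then $x_*>0$ and
\begin{equation}\label{eq:marginal}
\E v^2=\frac1{\xi''(q)},\qquad
\E v'^2+\frac{\xi'''(q)}{\xi''(q)^3}=2x_*\E v^3,\qquad
x_*-x(u)=O(q-u)\ \text{ as }u\uparrow q .
\end{equation}
\end{prop}
\begin{proof}
Take $k=n+1$ large, $\delta$ small, and $u=q-\delta$. We use the natural tree-like
path for $Q(\delta)$. All $k$ replicas share the initial variance $\xi'(0)$ and,
for $s\le u$, the increment $d\xi'(s)$, with exponent $x(s)/k$. For $u<s\le q$, the
first $n$ replicas share it with exponent $x(s)/n$, and the last replica receives
an independent one with exponent $x(s)$. This path satisfies the hypotheses of
Theorem \ref{thm:GT} with $\nu_*=x(u)/k$.

At $\Lambda=0$ the recursion factorizes over the branches, exactly as for two
replicas in \cite[Section 4.2]{BAJ}. A block of $j$ replicas with exponent $x/j$
contributes $j\phi$, so $\cP=kP(\mu)=kF$. The derivative of $\cP$ in
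$\Lambda_{1k}=\Lambda_{k1}$ is the tilted mean of $\varsigma_1\varsigma_k$, minus $u$. The
two spins are conditionally independent given $X_u$, with mean $\phi_y(u,X_u)$, so
this derivative is $\Gamma(u)-u$. By Corollary \ref{cor:sample}, $Q(\delta)$ is free.
By Theorem \ref{thm:GT}, $\cP$ is minimal at $\Lambda=0$. Hence $\Gamma(u)=u$.

For $u>\qea$ we have $x(u)=1$. With $s=\xi'(u)-\xi'(\qea)$,
\[
1-\Gamma(u)=e^{-s/2}\,\E\big[\sech(X_{\qea})\sech(X_{\qea}+\sqrt s\,g)\big],
\]
which is positive and analytic in $u\in(\qea,1]$. If $q>\qea$, then $\Gamma(u)=u$ on
an interval in this range, and so $\Gamma(1)=1$. This is impossible. Thus $q=\qea$,
and $q=\Gamma(q)<1$. As $\mu$ is not an atom, $x_*>0$.

Finally, differentiate $\Gamma(u)=u$ twice using (A5), as in \cite{AC1}. For $u<q$
close to $q$, this gives $\xi''\E\phi_{yy}^2=1$ and
\[
x(u)=\frac{\E\phi_{yyy}^2+\xi'''/\xi''^3}{2\,\E\phi_{yy}^3},
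\]
where everything is evaluated at $(u,X_u)$. The right side is Lipschitz in $u$,
and \eqref{eq:marginal} follows.
\end{proof}

\subsection{The third order expansion}

Let $k=n+2$, $T=\xi'(q)$ and $\eps=T-\xi'(q-\delta)$. For $u$ as in Theorem
\ref{thm:ultra}, define $z$ by $\xi'(u)=T-z\eps$. Since $\xi'$ is convex on $[0,1]$,
we have $z\in[5/4,4]$ when $\delta$ is small. Off the diagonal,
\[
\xi'(Q(\delta,u))=T\one\one^T+\eps D_0 ,
\]
where $D_0$ is the following matrix. Its entries are $0$ on the diagonal and among
the first $n$ indices, $-1$ between the first $n$ and the last two, and $-z$
between the last two.

Given symmetric matrices $D_1,D_2$ and numbers $x,a>0$, define
\begin{gather*}
E_3=D_0-D_2,\qquad E_2=E_3+x(D_2-D_1),\qquad E_1=E_2+axD_1,\\
\sS_j=\sum_{i,i'}\Big(D_{0,ii'}^j+(x-1)D_{2,ii'}^j+(a-1)xD_{1,ii'}^j\Big),\\
\sT=\frac1{ax}\Big(\tr E_1^3+(a-1)\tr E_2^3+a(x-1)\tr E_3^3\Big),
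\end{gather*}
where the powers inside traces are matrix powers. Unless stated otherwise,
$x=x_*$ and $a=1/k$. We call $(D_1,D_2)$ \emph{admissible}, with constant $L$, if
\begin{equation}\label{eq:admissible}
D_2\succeq D_1\succeq-L\one\one^T\qquad\text{and}\qquad E_1\one=0 .
\end{equation}

\begin{lem}\label{lem:expansion}
For admissible $(D_1,D_2)$ and small $\eps$ there is a path $\sq$, satisfying (1)
and (2) of Theorem \ref{thm:GT}, such that
\[
\cP(Q(\delta,u),\sq,0)=kF+\frac{\eps^3}6\,\E v^3\,(\sT+x_*\sS_3)+O(\eps^4).
\]
For fixed $k$, this is uniform over bounded sets of $(z,D_1,D_2,L)$.
\end{lem}
\begin{proof}
Define $u_\eps$ by $\xi'(u_\eps)=T-L\eps$. Let $\tilde\mu$ be obtained from $\mu$ by
moving the mass of $(u_\eps,q)$ to $u_\eps$. By \eqref{eq:marginal}, the two
distribution functions differ by $O(\eps^2)$ in $L^1$. They differ only where
$\Gamma(u)=u$. By (A4) and (A5),
\begin{equation}\label{eq:flatten}
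P(\tilde\mu)=F+O(\eps^4).
\end{equation}
Let $\tilde q$ be the quantile function of $\tilde\mu$, and define the path by
\[
A(\nu)=\begin{cases}
\xi'(\tilde q(k\nu))\one\one^T,&\nu<x_*/k,\\
T\one\one^T+\eps D_1,&x_*/k\le\nu<x_*,\\
T\one\one^T+\eps D_2,&x_*\le\nu<1 .
\end{cases}
\]
It is non-decreasing by \eqref{eq:admissible}, and it satisfies (1) and (2) with
$\nu_*=x(u_\eps)/k$. If $D_0,D_1,D_2$ are all replaced by $0$, then $\cP$ becomes
$kP(\tilde\mu)$. We compute the change in the two terms of
\eqref{eq:GT-functional} relative to this value.

The function $\theta\circ(\xi')^{-1}$ has derivatives $q$, $1/\xi''(q)$ and
$-\xi'''(q)/\xi''(q)^3$ at $T$. Also $\sS_1=\one^TE_1\one=0$. So the second term of
\eqref{eq:GT-functional} changes by
\begin{equation}\label{eq:explicit}
-\frac{\eps^2\,\sS_2}{4\xi''(q)}+\frac{\eps^3\,\xi'''(q)\,\sS_3}{12\xi''(q)^3}+O(\eps^4).
\end{equation}

For the first term, let $\rho$ be the single-spin measure with
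$\int e^{y\varsigma}d\rho=e^{\phi(q,y)}$. For $y\in\R^k$ put
\[
U(y)=\bigg(\E\Big[\int\exp\Big((y+\sqrt\eps\,Y)\cdot\varsigma
+\frac\eps2\varsigma^T(D_0-D_2)\varsigma\Big)d\rho^{\otimes k}\Big]^{x}\bigg)^{a},
\qquad Y\sim N(0,D_2-D_1).
\]
The last two steps of the recursion produce
$\frac1{ax}\log\E U(X\one+\sqrt\eps\,Y')$. Here $X$ is the common field at level
$u_\eps$ and $Y'\sim N(0,D_1+L\one\one^T)$. Consider the formal power series in $\eps$
\[
W(X)=e^{-kax\phi(q,X)}\Big[\exp\Big(\frac\eps2\sum_{i,j}D_{1,ij}\partial_i\partial_j\Big)U\Big](X\one).
\]
Its coefficients are polynomials in $x$, $a$, the entries of the $D_j$, and the
derivatives of $\phi(q,\cdot)$ at $X$. We claim that
\begin{equation}\label{eq:W}
W=1+ax\,(\eps^2c_2+\eps^3c_3)+\cdots,\qquad
c_2=\frac{\phi_{yy}^2}4\sS_2,\qquad
c_3=\frac{\phi_{yy}^3}6\sT+\frac{\phi_{yyy}^2}{12}\sS_3 .
\end{equation}

Suppose first that $x$ and $a$ are positive integers and that $E_1\one=0$. Then
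$W=\E\exp(\frac\eps2\varsigma^T\mathbf D\varsigma)$. Here $\varsigma$ consists of $kax$
independent spins with law proportional to $e^{X\varsigma}d\rho$, and
\[
\mathbf D=(D_0-D_2)\otimes I+(D_2-D_1)\otimes B+D_1\otimes\one\one^T,
\]
where $B$ is block diagonal with $a$ blocks of ones of size $x$. The matrix
$\mathbf D$ has zero diagonal and zero row sums, so we may center the spins. Their
variance is $\phi_{yy}$ and their third central moment is $\phi_{yyy}$. The only
contributions up to third order come from double edges, triple edges and
triangles. They give
\[
W=1+\frac{\eps^2}4\phi_{yy}^2\sum_{i,j}\mathbf D_{ij}^2
+\eps^3\Big(\frac{\phi_{yy}^3}6\tr\mathbf D^3
+\frac{\phi_{yyy}^2}{12}\sum_{i,j}\mathbf D_{ij}^3\Big)+\cdots .
\]
Counting entries gives $\sum\mathbf D_{ij}^r=ax\,\sS_r$. Diagonalizing $B$ and
$\one\one^T$ together gives $\tr\mathbf D^3=ax\,\sT$. This is \eqref{eq:W}.

To reach $(x,a)=(x_*,1/k)$, fix a linear map $\mathcal R$ that sends a vector to a
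symmetric matrix with zero diagonal and those row sums. Such a map exists
because $k\ge3$. For general $(x,a)$, replace $D_0$ by $D_0-\mathcal R(E_1\one)$. This
matrix is polynomial in $(x,a)$, it restores the condition $E_1\one=0$, and it
equals $D_0$ at $(x_*,1/k)$. The coefficients on both sides of \eqref{eq:W} are now
polynomials in $(x,a)$ that agree on positive integers. So they agree everywhere,
and the claim follows.

The heat operators for $D_1$ and for $L\one\one^T$ commute, and all derivatives of
$\log U$ in $y$ and $\eps$ of order at least one are bounded. Taylor's theorem
thus gives, with $X'=X+\sqrt{L\eps}\,g$,
\[
\E U(X\one+\sqrt\eps\,Y')
=\E\Big[e^{x_*\phi(q,X')}\Big(1+\frac{x_*}k(\eps^2c_2+\eps^3c_3)(X')\Big)\Big]
+O(\eps^4)\,e^{x_*\phi(q,X)} .
\]
We have perturbed the recursion for $\tilde\mu$ by a function of size $O(\eps^2)$. Up
to $O(\eps^4)$, the effect on $\E Z_0$ is the mean of $\eps^2c_2+\eps^3c_3$ at the time
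$q$ value of the local field process of $\tilde\mu$. By (A4), replacing $\tilde\mu$ by
$\mu$ in this mean costs another $O(\eps^4)$. Now add \eqref{eq:explicit} and
\eqref{eq:flatten}. By \eqref{eq:marginal}, the terms of order $\eps^2$ cancel and
those of order $\eps^3$ combine as stated.
\end{proof}

\subsection{Choice of the path}

\begin{lem}\label{lem:test}
For all large $n$ there are $c,L>0$ with the following property. For each
$z\in[5/4,4]$ there is an admissible pair $(D_1,D_2)$, bounded uniformly in $z$,
such that $\sT+x_*\sS_3\le-c$.
\end{lem}
\begin{proof}
Put $d=-(z-1)^2/9\in[-1,0)$, and let $\omega>0$ be small. Let $M_0$ vanish outside
the last $2\times2$ block, where it equals
$\left(\begin{smallmatrix}1&d\\d&1\end{smallmatrix}\right)$. Let $M_1$ have all entries
equal to $\alpha/n^2$ among the first $n$ indices, all entries equal to $\gamma/n$
between the first $n$ and the last two, and last block $-\omega I$. Set
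\[
D_2=D_0-xM_1,\qquad D_1=D_2-M_0,\qquad M=M_0+M_1 .
\]
Then $E_3=xM_1$, $E_2=xM$ and $E_1=x(M+aD_1)$. The condition $E_1\one=0$ consists of
two linear equations for $(\alpha,\gamma)$. Their solution satisfies
\[
\gamma=\omega-d+O(1/n),\qquad\alpha=2-2\gamma+O(1/n).
\]

Clearly $D_2-D_1=M_0\succeq0$. The matrix $D_1$ annihilates the vectors that are
supported on the first $n$ indices and sum to zero. It has the eigenvector
$(0,\dots,0,1,-1)$, with eigenvalue $z-1+d+x\omega>0$. On the remaining
two-dimensional space, the orthogonal complement of $\one$ is spanned by
$(-\frac2n,\dots,-\frac2n,1,1)$. There the quadratic form of $D_1$ equals
$2(3-z-d+x\omega)+O(1/n)$. This is positive for large $n$, because
$3-z-d=(4-z)(7-z)/9\ge0$. Hence $D_1\succeq-L\one\one^T$ for some $L$.

By the definitions, with entrywise powers in the second line,
\begin{align*}
x^{-2}\,\sT&=\tr M^3+3\tr M^2D_1+3a\tr MD_1^2+a^2\tr D_1^3+(x-1)\tr M_1^3,\\
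x^{-1}\sS_3&=x^{-1}\sum(D_0^3-D_2^3)+\sum(D_2^3-D_1^3)+a\sum D_1^3 .
\end{align*}
We let $n\to\infty$ and then $\omega\to0$; the convergence is uniform in $z$. In the
natural orthonormal basis of the two-dimensional space above, to leading order,
\[
M=\begin{pmatrix}\alpha/n&-d\sqrt{2/n}\\-d\sqrt{2/n}&1+d\end{pmatrix},\qquad
D_1=\begin{pmatrix}-x\alpha/n&-\sqrt{2n}\\-\sqrt{2n}&-z-1-d\end{pmatrix}.
\]
On $(0,\dots,0,1,-1)$ the two matrices act as $1-d$ and $z-1+d$. Therefore
\[
\tr M^3\to2+6d^2,\qquad\tr M^2D_1\to4d-2d^2-4zd-2,\qquad a\tr MD_1^2\to2+2d,
\]
and the last two terms of $x^{-2}\sT$ vanish. The three terms of $x^{-1}\sS_3$ tend
to $-12d$, $2+2(z+d)^3-2z^3$ and $-4$. Adding up,
\[
x^{-2}(\sT+x\sS_3)\to6d(z-1)^2+6zd^2+2d^3=(6z-54+2d)\,d^2\le-30d^2 .
\]
Since $\abs d\ge1/144$, it suffices to take $\omega$ small and then $n$ large.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{thm:ultra}}}]
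Take $n$ large enough for Theorem \ref{thm:GT} and Lemma \ref{lem:test}. Since
$v>0$, Lemma \ref{lem:expansion} gives $\cP(Q(\delta,u),\sq,0)<kF$ for small $\delta$,
uniformly in $u$. By Theorem \ref{thm:GT}, $Q(\delta,u)$ is not free.
\end{proof}

\section{Free energy barriers in Ising spin models}\label{sec:ising}

We now contradict Assumption \textbf{NB}. The parameters are chosen in the order
$\delta$, $\kappa\le\delta^2$, $\eta$, $t$, each sufficiently small given the previous
ones, and then $N\to\infty$. The constants $c$, $C$, $c_j$, $C_1$ and $r_0$ depend only
on $(\xi,h)$.

Write $H(\sigma)=\sqrt N\,G\cdot\Phi(\sigma)$, where $G$ is a standard Gaussian vector
and $\Phi(\sigma)=(\beta_p(\sigma/\sqrt N)^{\otimes p})_{p\ge1}$. Since $\Sigma_N$ is
finite, we may regard $G$ as finite dimensional. Let
$\cL=\frac12(\Delta-G\cdot\nabla)$ be the Ornstein--Uhlenbeck generator. For
$S\subset\Sigma_N$ and $m\in\cM$ define
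\[
f_S(G)=\frac1N\log\int_Se^{H(\sigma)+h\sum_i\sigma_i}d\sigma,\qquad
B_m=f_{C_m}-f_{S_m},\qquad
\Theta_m=\pi_{C_m}(\Phi)-\pi_{S_m}(\Phi).
\]
Thus $B_m$ is the height of the barrier around the core of $m$, and
$\nabla B_m=\Theta_m/\sqrt N$. By Lemma \ref{lem:geometry}(c),
\begin{equation}\label{eq:no-barrier}
\max_{m\in\cM}B_m\le o(1)\quad\text{w.h.p.}
\end{equation}
A direct computation gives
\begin{equation}\label{eq:generator}
\cL f_S=\frac12\Big(\xi(1)-\pi_S^{\otimes2}\big(\xi(R_{12})\big)-\frac1N\pi_S(H)\Big).
\end{equation}
For nonempty $S$, both $f_S$ and $\cL f_S$ are bounded by $C(1+\max\abs H/N)$. The
sets $C_m$ and $S_m$ are nonempty. So, by (A1), events of probability $o(1)$
contribute $o(1)$ to all the expectations below.

\subsection{The response of a pure state to the disorder}

Since $\mu$ is not an atom and $q=\max\supp\mu$,
\[
\gamma_*=\frac12\Big(\xi(q)-\int\xi\,d\mu\Big)>0 .
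\]

\begin{lem}\label{lem:drift}
W.h.p., every $S$ as in Lemma \ref{lem:geometry}(a) satisfies
$\abs{\cL f_S+\gamma_*}\le C_1r/2$. In particular, $\abs{\cL B_m}\le C_1\delta$ for
every heavy $m$.
\end{lem}
\begin{proof}
By (A3) and Markov's inequality, w.h.p.\ the set where $H/N$ differs from
$\xi(1)-\int\xi\,d\mu$ by more than $\kappa$ has exponentially small Gibbs measure. For
small $\eta$, it also has exponentially small measure under $\pi_S$. By Lemma
\ref{lem:geometry}(a), $\pi_S^{\otimes2}(\xi(R_{12}))=\xi(q)+O(r)$. Insert these in
\eqref{eq:generator}.
\end{proof}

The next lemma is the only place where Theorem \ref{thm:ultra} is used. Let
$w_m=m-m_{S_m}$, and let $V_m$ be the span of $m$ and $w_m$.

\begin{lem}\label{lem:separation}
W.h.p., all heavy $m$ and $m'$ satisfy
\[
\abs{\Theta_m-\Theta_{m'}}\ge c\sqrt\delta\,\dist(m',V_m)-C\delta .
\]
\end{lem}
\begin{proof}
Apply \eqref{eq:costly} to the compact set of matrices in Theorem \ref{thm:ultra}.
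For small $\kappa$ and $\eta$, Corollary \ref{cor:sample} then shows that two samples
from $\pi_{S_m}$ have overlap at least $q-\frac32\delta$ with probability $1-o(1)$. So
$\norm{m_{S_m}}^2\ge q-\frac32\delta-o(1)$. Since $\ip m{m_{S_m}}=q-\delta+o(1)$,
\eqref{eq:norm-m} gives
\begin{equation}\label{eq:w}
\norm{w_m}^2\ge\delta/3,\qquad\abs{\ip{w_m}m}\le2\delta .
\end{equation}

Fix $p\ge2$ with $\beta_p\ne0$. For unit vectors $e_1,\dots,e_p$ let
$f(\sigma)=\prod_i\ip{e_i}\sigma$. By Lemma \ref{lem:geometry}(a), each
$\ip{e_i}{\sigma-m}$ has second moment $O(\delta)$ under $\pi_{C_m}$ and $\pi_{S_m}$, and
$\norm{m_{C_m}-m}=O(\delta)$. Expanding $f$ around $m$, we get
\[
\pi_{C_m}(f)-\pi_{S_m}(f)=Df(m)[w_m]+O(\delta),
\]
and likewise for $m'$. Now $\beta_pf$ is the inner product of $\Phi$ with a unit
tensor. Hence
\[
\abs{\Theta_m-\Theta_{m'}}\ge\abs{\beta_p}\,
\big\lvert Df(m')[w_{m'}]-Df(m)[w_m]\big\rvert-C\delta .
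\]
Choose $e_1\perp V_m$ with $\ip{e_1}{m'}=\dist(m',V_m)$. Let
$e_2=w_{m'}/\norm{w_{m'}}$ and $e_3=\dots=e_p=m'/\norm{m'}$. Then $Df(m)[w_m]=0$. By the
second bound in \eqref{eq:w},
\[
Df(m')[w_{m'}]=\dist(m',V_m)\,\norm{w_{m'}}\,\norm{m'}^{p-2}+O(\delta).
\]
The first bound in \eqref{eq:w} completes the proof.
\end{proof}

\subsection{Exponentially many states}

Let $(G_s)_{0\le s\le2t}$ be the stationary Ornstein--Uhlenbeck process. Let $m_0$
maximize $f_{C_m}(G_0)$ over $\cM$, with a fixed rule for ties. Let $\cM_t$ be the set
of $m\in\cM$ whose core has Gibbs measure at least $e^{-\eta N/2}$ for the disorder
$G_t$.

The difference of the Hamiltonians at two times in $[0,2t]$ is a copy of $H$
multiplied by $O(\sqrt t)$. By (A1), for small $t$ it is w.h.p.\ at most $\eta N/8$
in absolute value, uniformly on $\Sigma_N$. Together with Lemma
\ref{lem:geometry}(b), this has two consequences. First, $m_0\in\cM_t$ w.h.p.
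Second, for each fixed $s\le2t$, w.h.p.\ every $m\in\cM_t$ is heavy for $G_s$.

Let $\varrho$ be the conditional law of $m_0$ given $G_t$, further conditioned on
$m_0\in\cM_t$. If that event has conditional probability below $1/2$, which happens
with probability $o(1)$, we omit the further conditioning. Put
$r_0=\gamma_*/(2C_1)$ and $c_1=\gamma_*^2/(72\,\xi(1))$.

\begin{lem}\label{lem:entropy}
W.h.p., every $m'\in\cM_t$ satisfies $\varrho(\norm{m-m'}\le r_0)\le2e^{-c_1tN}$.
\end{lem}
\begin{proof}
Let $K'=K_{m'}(2r_0)$ and $Y=\max_mf_{C_m}-f_{K'}$. If $\norm{m_0-m'}\le r_0$, then
$C_{m_0}\subset K'$, and so $Y(G_0)\le0$.

By reversibility, given $G_t$, the process $(G_{t-s})_{s\le t}$ is an
Ornstein--Uhlenbeck process started at $G_t$. Since $K'\supset C_{m'}$, Lemma
\ref{lem:drift} shows that $\cL f_{K'}(G_{t-s})\le-\gamma_*/2$ outside an event of
probability $o(1)$ that does not depend on $m'$. By Dynkin's formula, w.h.p.\ and
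uniformly in $m'$,
\[
\E[f_{K'}(G_0)\,|\,G_t]\le f_{K'}(G_t)-\gamma_*t/2+o(1)\le F-\gamma_*t/2+o(1).
\]
By Lemma \ref{lem:geometry}(b), $\max_mf_{C_m}(G_0)\to F$ in $L^1$. Hence w.h.p.\
$\E[Y(G_0)\,|\,G_t]\ge\gamma_*t/3$ for all $m'$. Given $G_t$, the variable $Y(G_0)$ is a
$2\sqrt{t\xi(1)/N}$-Lipschitz function of a standard Gaussian vector. Gaussian
concentration gives $\prob(Y(G_0)\le0\,|\,G_t)\le e^{-c_1tN}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $y>0$ be a constant, depending only on $(\xi,h)$, to be fixed below. For
$s\in[t,2t]$ define
\[
\Xi_s=\frac1{yN}\log\sum_m\varrho(m)\,e^{yNB_m(G_s)},\qquad
\varrho_s(m)=\varrho(m)\,e^{yN(B_m(G_s)-\Xi_s)} .
\]
By \eqref{eq:no-barrier}, $\Xi_s\le o(1)$ w.h.p., and so $\E\,\Xi_s\le o(1)$. We will show
that $\E\,\Xi_{2t}$ is nevertheless bounded below by a positive constant.

By Lemma \ref{lem:geometry}(b), $\E B_{m_0}(G_0)\ge-o(1)$. By Lemma \ref{lem:drift} and
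Dynkin's formula, $\E B_{m_0}(G_s)\ge-2C_1\delta t-o(1)$ for $s\le2t$. Given $G_t$, the
vector $m_0$ is independent of $(G_s)_{s\ge t}$. Jensen's inequality thus gives
\begin{equation}\label{eq:start}
\E\,\Xi_s\ge\E B_{m_0}(G_s)-o(1)\ge-2C_1\delta t-o(1),\qquad t\le s\le2t .
\end{equation}
Since $\Xi_s\le o(1)$ w.h.p., Markov's inequality shows that $\Xi_s\ge-8C_1\delta t$ with
probability at least $3/4-o(1)$. Take $\delta\le c_1/(16C_1y)$. By
\eqref{eq:no-barrier} and Lemma \ref{lem:entropy}, with probability at least $1/2$,
every ball of radius $r_0$ centered in $\cM_t$ has $\varrho_s$-measure at most
$e^{-c_1tN/3}$.

For each $m$, the vectors of norm at most $1$ that lie within $r_0/4$ of the plane
$V_m$ can be covered by $O(r_0^{-2})$ sets of diameter $r_0$. On the event above,
$\varrho_s^{\otimes2}$ therefore gives mass $1-o(1)$ to pairs with
$\dist(m',V_m)\ge r_0/4$. By Lemma \ref{lem:separation}, for small $\delta$,
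\begin{equation}\label{eq:variance}
\E\Var_{\varrho_s}(\Theta_m)
=\frac12\E\,\varrho_s^{\otimes2}\big(\abs{\Theta_m-\Theta_{m'}}^2\big)\ge c_2\delta ,
\end{equation}
where $c_2>0$ does not depend on $y$.

The measure $\varrho$ depends only on $G_t$, so Dynkin's formula applies to $\Xi_s$ on
$[t,2t]$:
\[
\E\,\Xi_{2t}=\E\,\Xi_t+\int_t^{2t}\E\Big[\varrho_s(\cL B_m)
+\frac y2\Var_{\varrho_s}(\Theta_m)\Big]ds .
\]
Fix $y=8C_1/c_2$. By \eqref{eq:start}, Lemma \ref{lem:drift} and \eqref{eq:variance},
\[
\E\,\Xi_{2t}\ge-2C_1\delta t-C_1\delta t+4C_1\delta t-o(1)=C_1\delta t-o(1).
\]
This contradicts $\E\,\Xi_{2t}\le o(1)$. So Assumption \textbf{NB} is false, and
$\liminf\E b_N>0$ whenever $\mu$ is not an atom. The theorem follows from Lemma
\ref{lem:gap}. \qed

\section{Free energy barriers in Spherical Models}\label{sec:sph}

The argument above used the hypercube in only a few places. We go through them in
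order.

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{thm:sph}}}]
\emph{The spectral gap.} Define $b_N$ as in Definition \ref{def:barrier}, with $m$
ranging over $\norm m\le1$. It concentrates as before. The function
$f=\min\{1,\frac N2(\ip m\sigma-r)_+\}$ has $\abs{\nabla f}^2\le N/4$ on $\partial K$ and
zero gradient elsewhere. Its variance is at least $\pi(K^c)\pi(K\setminus\partial K)$.
Hence $\lambda_1\le Ne^{-Nb_N}$ as soon as $e^{Nb_N}>2$. It is again enough to
contradict Assumption \textbf{NB}. Lemma \ref{lem:geometry} and Corollary
\ref{cor:sample} use only the inner product, and are unchanged.

\emph{The Parisi functional.} For $b\ge1$, replace the uniform measure on $\{\pm1\}$ by
\[
\rho_b(d\varsigma)=(2\pi)^{-1/2}e^{(b-1)/2-b\varsigma^2/2}\,d\varsigma .
\]
The terminal condition in \eqref{eq:pde} becomes
$\log\int e^{y\varsigma}d\rho_b$, and
\[
\phi(u,y)=\frac{y^2}{2(b-\psi(u))}+\phi(u,0),\qquad\psi(u)=\int_u^1\xi''(s)x(s)\,ds .
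\]
The free energy is the minimum of the resulting functional over $(\mu,b)$, and the
optimal $\mu$ is the Parisi measure \cite{TalSph,ChenSph}. At the minimizer,
$b>\psi(0)$, $\Gamma(u)=u$ on $\supp\mu$, and $b=\psi(\qea)+1/(1-\qea)$
\cite[Section 5]{BAJ}. Fix this $b$. Facts (A1)--(A3) hold for spherical models
\cite{TalSph,ChenSph}. The identities in (A5) and the Lipschitz dependence of
$\Gamma$ on $x$ can be read off from the formula for $\phi$. Here $\phi_{yy}$ is
deterministic and $\phi_{yyy}=0$. Moreover $\Gamma'=\xi''/(b-\psi)^2$ is analytic on
$(\qea,1]$, and $\Gamma(1)=1-1/b<1$. This is what Proposition \ref{prop:marginal}
requires.

\emph{The Guerra--Talagrand bound.} We may assume that $\eps_N\ge N^{-1/4}$. The shell
$\abs{\norm\sigma^2-1}\le\eps_N$ has standard Gaussian measure tending to one. On it,
$\rho_b^{\otimes N}$ has density $e^{o(N)}$ with respect to that measure. Radial
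projection from the shell to the sphere changes the Hamiltonian by $o(N)$, because
$\E\sup\abs{\nabla H}=O(\sqrt N)$ there. So the constrained partition function on the
sphere is at most $e^{o(N)}$ times the one for $\rho_b^{\otimes N}$, in which the whole
overlap matrix, including its diagonal, is within $O(\eps_N)$ of $Q$. From here the
proof of Theorem \ref{thm:GT} applies verbatim. The functional $\cP$ is finite for
the paths we use, when $\delta$ and $\Lambda$ are small, since $b>\psi(0)$.

\emph{The expansion.} The formal identity \eqref{eq:W} was proved for a general
single-spin measure $\rho$. All functions in the recursion are now quadratic
polynomials, with coefficients analytic in $\eps$. So the remainder after the last two
steps is $O(\eps^4)(1+X^2)$. As $b>\psi(0)$, its effect on $\E Z_0$ is $O(\eps^4)$. The
functions $c_2$ and $c_3$ are constants. Thus Lemma \ref{lem:expansion} and Theorem
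\ref{thm:ultra} hold.

\emph{The final step.} In Section \ref{sec:ising}, restrict $\cM$ to
$\norm m^2\ge q-4\kappa$. By \eqref{eq:norm-m}, this discards no heavy vector. Since
$q<1$, the sets $C_m$ and $S_m$ then have volume at least $e^{-CN}$, which replaces
their being nonempty. The set $\cM$ is compact, we choose $m_0$ measurably, and sums
over $\cM$ become integrals. Dynkin's formula is justified by truncating the series
defining $H$. Nothing else changes.
\end{proof}

\section{Examples and Applications}\label{sec:examples}

\begin{proof}[\textbf{\emph{Proof of Corollary \ref{cor:SK}}}]
In both cases the replica symmetric formula is not the free energy \cite{Ton}, so
$\mu$ is not an atom. The mixing time of a reversible chain is at least
$(\lambda_1^{-1}-1)\log2$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary \ref{cor:transition}}}]
For $\beta>\beta_s$ the Parisi measure is not an atom. Apply Theorem \ref{thm:main} or
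Theorem \ref{thm:sph}.
\end{proof}

\begin{rem}
In particular, the pure $p$-spin models with odd $p\ge3$ mix exponentially slowly at
every temperature in their RSB phase, for both kinds of spins. The converse of our
theorems is false in general, since slow mixing can begin inside the replica
symmetric phase \cite{BAJ}. Our results concern worst-case initial conditions and say
nothing about dynamics started from a uniformly random configuration.
\end{rem}

\appendix

\section{Standard facts about the Parisi formula}\label{app}

The following hold for every Ising model, convex or not. When $\beta_1\ne0$, the
statements about \eqref{eq:pde} are applied with external field $h+\beta_1g$ and
averaged over $g$.

\begin{enumerate}
\item[(A1)] \emph{Gaussian estimates.} We have $\E\max\abs H\le CN$. The quantity
$\frac1N\max\abs H$, and $\frac1N$ times the logarithm of any constrained partition
function of $k$ replicas, deviate from their means by more than $\eps$ with
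probability at most $2e^{-N\eps^2/(2k^2\xi(1))}$ \cite{PanBook}.

\item[(A2)] \emph{The Parisi formula.} The free energy
$\frac1N\E\log\int e^{H+h\sum_i\sigma_i}d\sigma$ converges to $F=\min P$
\cite{Gue,TalPF,PanPF}. The minimizer is unique \cite{AC2}, and hence depends
continuously on $\xi$.

\item[(A3)] \emph{Differentiability.} The limiting free energy of $\beta^2\xi$ is
differentiable in $\beta$, with derivative $\xi(1)-\int\xi\,d\mu$ at $\beta=1$. If all
$\beta_p$ are nonzero, then $\E\pi^{\otimes2}(R_{12}\in\cdot)$ converges weakly to $\mu$
\cite{PanDiff}, \cite[Section 3.7]{PanBook}.

\item[(A4)] \emph{Regularity.} For any measure on $[0,1]$, the spatial derivatives of
$\phi$ of order at least one are bounded and Lipschitz in $u$, and $\phi_{yy}>0$. The
local field process is the solution of
\[
dX_u=\xi''(u)x(u)\phi_y(u,X_u)\,du+\sqrt{\xi''(u)}\,dW_u,\qquad X_0=h+\beta_1g .
\]
The function $\phi_y$, and hence $X$, is Lipschitz in $x\in L^1$ for the supremum norm
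\cite{AC1,JT}.

\item[(A5)] \emph{Optimality conditions.} Let $\Gamma(u)=\E\phi_y(u,X_u)^2$. The
derivative of $P$ at the measure with distribution function $x$, in the direction
$\tilde x-x$, is
\[
\frac12\int_0^1\xi''(u)\big(\tilde x(u)-x(u)\big)\big(\Gamma(u)-u\big)\,du .
\]
For the Parisi measure, $\Gamma(u)=u$ on $\supp\mu$. By It\^o's formula, with all
functions evaluated at $(u,X_u)$,
\[
\Gamma'=\xi''\,\E\phi_{yy}^2,\qquad
\frac d{du}\E\phi_{yy}^2=\xi''\,\E\big[\phi_{yyy}^2-2x\phi_{yy}^3\big],
\]
the latter for almost every $u$ \cite{AC1,ChenVar}.
\end{enumerate}

\end{document}
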